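# Square-free determinants and the entropy of large random integer matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the determinant of a uniformly random $N\times N$ matrix of zeros and ones is square-free with probability tending to $\prod_{j\ge2}\zeta(j)^{-1}=0.4357\ldots$. The same holds for every fixed bounded entry distribution that is not confined to a residue class. This proves a conjecture of Nguyen and Wood for these distributions. The main step is to determine the Shannon entropy of the determinant up to a polylogarithmic additive error.

## 1. Introduction

Let $S_N(H)$ count the $N\times N$ integer matrices with entries in $[-H,H]$ and square-free determinant. Ostafe and Shparlinski [OS] proved that, for fixed $N\ge2$,
$$\frac{S_N(H)}{(2H+1)^{N^2}}=\mathfrak S_N+O_N(H^{-\gamma_N}),\qquad \mathfrak S_N=\prod_{j=2}^{N+1}\zeta(j)^{-1},$$
with $\gamma_N$ slightly larger than $1/2$.

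A different obstacle appears when the entries are bounded and $N\to\infty$. The determinant then has size $N^{(1/2+o(1))N}$, while a row takes only $e^{O(N)}$ values. Exposing a row therefore gives no useful bound on the probability that $p^2$ divides the determinant for some superexponentially large prime $p$. The best previous results that I know in this regime are the following.

* Wood [Wo] found the limiting law of the cokernel at any finite set of primes. This bounds the upper limit of the square-free probability by $\prod_{j\ge2}\zeta(j)^{-1}$.
* Nguyen and Wood [NW] found the limiting probability that the cokernel is cyclic. Their method excludes quotients $(\mathbb Z/p)^2$ for all large $p$, but not quotients $\mathbb Z/p^2$. They leave the square-free probability open and conjecture that the upper bound coming from [Wo] is the limit [NW, §1.1]. I know of no earlier proof that the lower limit is positive for any fixed entry distribution.
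* Bary-Soroker and Kozma [BK] showed, for a distribution on $\{0,\pm1\}$, that the determinant is unlikely to be a perfect square.
* For a uniform sign matrix $M_N$, Vu [Vu] conjectures that $\mathbb P(\det M_N=a)\le N^{-(1/2+o(1))N}$ for all $a\neq0$. He records that only exponential bounds are known, and that even superexponential size of the support is open. Shah [Sh] constructed $\Omega(2^N/N)$ distinct values.

(The arXiv version of [NW] prints the conjectured constant with an extra factor $\zeta(2)^{-1}$. The local factor given by [Wo] is $(1+\frac1{p-1})\prod_{j\ge1}(1-p^{-j})=\prod_{j\ge2}(1-p^{-j})$, so that factor is a misprint.)

### Results

Fix $0<\alpha\le1/2$ and $T\ge1$. Let $A_N$ be an $N\times N$ matrix of independent copies of a random integer $\xi$ with variance $\sigma^2$. The law of $\xi$ may depend on $N$. We assume that
$$\mathbb P(\xi\equiv r \bmod p)\le1-\alpha\ \text{ for all primes } p\text{ and all }r,\qquad |\xi|\le N^T,\qquad \mathbb E\xi^4\le T\sigma^4. \tag{1}$$
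Implied constants depend only on $\alpha$ and $T$.

**Theorem 1.** We have
$$\mathbb P(\det A_N\text{ is square-free})=\prod_{j\ge2}\zeta(j)^{-1}+O(N^{-1/6}).$$

The large primes are handled by the next theorem. Here $\mathbf H$ denotes Shannon entropy, with natural logarithms.

**Theorem 2.** Put $\Sigma=\sigma^N\sqrt{N!}$.

(a) $\mathbf H(\det A_N)=\log\Sigma+O(\log^{16}N)$.

(b) Let $t>0$. Suppose that $\mathcal S\subset\mathbb Z$ has at most $e^{-t}x$ elements in $[-x,x]$ for every $x\ge\Sigma$. Then
$$\mathbb P(\det A_N\in\mathcal S)=O(t^{-1}\log^{16}N).$$

Thus the determinant avoids, with high probability, any prescribed set of density $\exp(-\log^{17}N)$.

**Corollary 3.** Uniformly for all integers $H\ge1$,
$$S_N(H)/(2H+1)^{N^2}=\mathfrak S_N+O(N^{-1/6}).$$
Together with [OS], this gives $S_N(H)\sim\mathfrak S_N(2H+1)^{N^2}$ whenever $N+H\to\infty$.

**Corollary 4.** The determinant of a uniform sign matrix $M_N$ takes at least $2^{-N}\sqrt{N!}\,e^{-O(\log^{16}N)}$ values. For all $a$ outside a set of total probability $O(1/\log N)$,
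$$\mathbb P(\det M_N=a)\le 2^N(N!)^{-1/2}e^{\log^{17}N}=N^{-(1/2+o(1))N}.$$

Indeed, $\det M_N$ has the law of $2^{N-1}\det A_{N-1}$ with $\xi$ uniform on $\{0,1\}$. The first claim follows from Theorem 2(a). For the second, apply (b) to the set of values of probability at least $e^t/\Sigma$, with $t=\frac12\log^{17}N$.

Corollary 4 is Vu's conjecture for almost every value; I do not prove it for every value. Nguyen and Wood also allow sparse laws, with $\alpha\to0$, and varying laws without the fourth moment condition. Those cases are not treated here.

### The idea

We compare two elements of the cokernel: the class of a fresh random row and the class of a coordinate vector. Sumset inequalities show that the random row is closer to uniform by a definite factor. A Schur complement identity shows that passing from dimension $n-1$ to dimension $n$ replaces a coordinate vector by a random row. So the distance from uniformity contracts as the dimension grows.

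The entropy sumset calculus comes from Ruzsa [Ru] and Tao [Ta], and the use of binary expansions for dilates from Bukh [Bu]. Lemma 6 uses the "watch list" idea of [NW]. Section 5 adapts the level sets of Halász [Ha] and the comparison with lazy vectors of Kahn, Komlós and Szemerédi [KKS].

## 2. Preliminaries

We may assume that $N$ is large. Put $\ell=\log N$ and $B=\lceil N^T\rceil$. Take an infinite array of independent copies of $\xi$, and let $A_n$ be its top left $n\times n$ corner. All dimensions $n$ below lie in $[N/3,N]$. Every minor of $A_N$ has absolute value at most $(NB)^N\le2^{N^2}$.

Let $\eta$ be the difference of two independent copies of $\xi$. Then $\mathbb P(p\nmid\eta)\ge\alpha$ for every prime $p$, and so $\sigma^2\ge\alpha/2$. Write $\|\theta\|$ for the distance from $\theta$ to $\mathbb Z$, and let $\phi(\theta)=\mathbb Ee^{2\pi i\theta\xi}$. Since $|\phi(\theta)|^2=\mathbb E\cos(2\pi\eta\theta)$,
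$$|\phi(\theta)|\le\exp(-4\,\mathbb E\|\eta\theta\|^2). \tag{2}$$

We often use *Odlyzko's bound*. Suppose that a vector over a field has independent coordinates, each taking any given value with probability at most $1-\beta$. Then it lies in a given subspace of codimension $k$ with probability at most $(1-\beta)^k$. This holds because some $k$ coordinates are determined by the others on that subspace.

If $A$ and $A'=\begin{pmatrix}A&y\\x&*\end{pmatrix}$ are invertible, block inversion gives
$$(u,a)\,A'^{-1}\binom vb=uA^{-1}v+\frac{\det A}{\det A'}\,(a-uA^{-1}y)(b-xA^{-1}v). \tag{3}$$

**Lemma 5.** With probability $1-O(e^{-cN})$, the following holds for all primes $p$ simultaneously. Every nonzero $v\in\mathbb F_p^n$ orthogonal to the first $\lfloor n/2\rfloor$ columns of $A_n$ has at least $N^{2/3}$ nonzero coordinates.

*Proof.* Otherwise some $s=\lfloor N^{2/3}\rfloor$ rows of this $n\times\lfloor n/2\rfloor$ matrix are dependent modulo some prime. We may take the prime to be at most $(sB)^s$: either it divides a nonzero $s\times s$ minor of these rows, or all such minors vanish and $p=2$ works. By Odlyzko's bound, the probability is at most $n^s(sB)^s s(1-\alpha)^{\lfloor n/2\rfloor-s}$. ∎

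Put $m_0=\lceil12\ell/\alpha\rceil$. Call $n$ *regular* if both of the following hold.

* $A_n$ is invertible and $\|A_n^{-1}\|_{\rm op}\le N^{12}$.
* The first $n+m_0$ columns of the array, truncated to length $n$, generate $\mathbb Z^n$. The same is true for the rows.

**Lemma 6.** Each $n$ is regular with probability $1-O(N^{-10})$.

*Proof.* We use [LTV, Theorem 1.1]. It states that if an $n\times n$ matrix has independent entries $a_{ij}$ with $\sum\mathbb Ea_{ij}^2\le K_0n^2$ and $\sup_u\mathbb P(|a_{ij}-u|<1)\le b_0<1$, then
$$\mathbb P(s_{\min}\le\varepsilon/\sqrt n)\le C\varepsilon+2e^{-cn}\qquad(\varepsilon\ge0),$$
where $s_{\min}$ is the least singular value and $C,c>0$ depend only on $K_0,b_0$. By Paley–Zygmund, $\mathbb P(|\eta|>\sigma)\ge1/(16T)$. So the theorem applies to $2A_n/\sigma$, and $\varepsilon=N^{-11}$ gives the first condition.

For the second condition it suffices, by symmetry, to show that the columns span modulo every prime. For a given $p$, the rows of the $n\times(n+m_0)$ matrix are dependent with probability at most $n(1-\alpha)^{m_0}\le N^{-11}$. This handles all $p\le N$.

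For $p>N$, expose the columns in order. Say that a step *fails* for $p$ if, modulo $p$, the earlier columns span a proper subspace that contains the new column. Each of the first $n-m_0$ steps fails with conditional probability at most $N^{-12}$. For the last $2m_0$ steps we may assume the event of Lemma 5, which is already determined. The subspace then has a normal vector $v$ with at least $N^{2/3}$ nonzero coordinates. By Fourier inversion and (2), the conditional probability of failure is at most
$$\frac1p\sum_{a\bmod p}\exp\Big(-4\sum_l\mathbb E\|\eta av_l/p\|^2\Big)\le\frac1p\sum_{a\bmod p}e^{-4\alpha N^{2/3}\|a/p\|^2}=O(N^{-1/3}).$$
Here we kept only the terms with $p\nmid\eta v_l$ and applied Jensen's inequality. These bounds sum, over all steps, to at most $N^{-1/4}$.

Suppose that $A_n$ is invertible and the columns do not span modulo $p$. Then more than $m_0\ge60$ steps fail for $p$, and the first failure occurs at some step $j\le n$. At that step $p$ divides the nonzero gcd of the maximal minors of the first $j$ columns. Given these columns, there are at most $N^2$ such primes. Each has conditional probability at most $(N^{-1/4})^{60}$ of 60 further failures. Summing over $j$ gives $O(N^{-12})$. ∎

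Put $L_n=\mathbb E\log\max(1,|\det A_n|)$. When $n-1$ and $n$ are regular, the Schur complement $\det A_n/\det A_{n-1}$ and its reciprocal are both at most $N^{O(1)}$ in absolute value. Hence
$$L_n-L_{n-1}=O(\ell). \tag{4}$$

## 3. Three entropy inequalities

### The labelled cokernel

Write $A=A_n$. If $A$ is invertible, write its cokernel in the standard form
$$G=G_n=\bigoplus_{i=1}^n\mathbb Z/s_i,\qquad s_{i+1}\mid s_i.$$
Give $G$ the pairing $\langle w,w'\rangle=\sum_i w^{(i)}w'^{(i)}/s_i\in\mathbb Q/\mathbb Z$.

The form $uA^{-1}v \bmod 1$ is a perfect pairing between the row quotient $\mathbb Z^n/\mathbb Z^nA$ and the column quotient $\mathbb Z^n/A\mathbb Z^n$. A *labelling* is a pair of isomorphisms $u\mapsto\bar u$ and $v\mapsto\bar v$ from these two groups to $G$ such that
$$\langle\bar u,\bar v\rangle\equiv uA^{-1}v\pmod 1.$$
Either isomorphism may be chosen freely and determines the other. Given $A$, choose a labelling uniformly at random, independently of the rest of the array. If $A$ is singular, put $G=0$.

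Thus $\mathbb E\log|G|=L_n$. If $n$ is regular, then $G$ can be generated by $m_0$ elements. So for a random $W\in G$ and an integer $t\neq0$,
$$\mathbf H(W\mid tW,G)\le\mathbb E\log|\{w\in G:tw=0\}|=O(\ell\log|t|). \tag{5}$$

Let $x_i$ and $y_i$ be row $n+i$ and column $n+i$ of the array, truncated to length $n$. Let $\mathbf e=(0,\dots,0,1)$. Put
$$X_i=\bar x_i,\qquad Y_i=\bar y_i,\qquad E=\bar{\mathbf e},\qquad E'=\overline{\mathbf e^{\mathsf T}},\qquad \mathcal F_m=(G,X_1,\dots,X_m,Y_1,\dots,Y_m).$$
Three operations preserve the joint law of the array and the labelling:

* transposition;
* permuting the rows $x_i$;
* permuting the first $n$ columns of the array and transporting the labelling.

The last operation fixes $G$ and all $X_i,Y_i$, and it permutes the coordinates of each $x_i$.

If $W\in G$ and $Z$ determines $G$, define the *deficiency*
$$\mathbf D(W\mid Z)=L_n-\mathbf H(W\mid Z)\in[0,N^2].$$
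Gibbs' inequality says that, for every real function $\psi$,
$$\mathbb E\psi(Z,W)\le\mathbf D(W\mid Z)+\mathbb E\log\Big(\frac1{|G|}\sum_{w\in G}e^{\psi(Z,w)}\Big). \tag{6}$$
We use submodularity in the following form, also conditionally. If $P$ and $Q$ each determine $R$, and together determine $S$, then
$$\mathbf H(R)+\mathbf H(S)\le\mathbf H(P)+\mathbf H(Q). \tag{7}$$

Let $\kappa_n=\mathbb E\log|\operatorname{Aut}G|$, and define
$$d(m)=\mathbf D(X_{m+1}\mid\mathcal F_m),\qquad f(m)=\mathbf D(E\mid\mathcal F_m),\qquad u_n(m)=2mL_n+\kappa_n-\mathbf H(\mathcal F_m).$$
The dependence of $d$, $f$ and $\mathcal F_m$ on $n$ is suppressed. Conditioning increases deficiency. Together with the symmetries and the chain rule, this shows that $d$ and $f$ are nondecreasing and that
$$0\le u_n(m+1)-u_n(m)\le2d(m+1). \tag{8}$$

### Changing the dimension

**Lemma 7.** For all $m\ge m_0$,
$$2f(m)\le u_{n-1}(m+1)-u_n(m)+O(m\ell).$$

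*Proof.* Consider the table $\Theta_n(m)=(\langle X_i,Y_j\rangle)_{i,j\le m}$. Let $\Theta^+$ be the larger table obtained by adjoining $E$ to the $X_i$ and $E'$ to the $Y_j$. The tables and tuples in this proof take at most $\exp(O(mN^3))$ values, and $\log|\operatorname{Aut}G|\le N^3$. So by Lemma 6, failure of regularity contributes $O(m)$ to each estimate below.

Let $\operatorname{Aut}G$ act on the $Y_j$, and by the inverse adjoint on the $X_i$. Given the array, $\mathcal F_m$ is uniform on its orbit, and the orbit determines the table. If $n$ is regular, the $X_i$ generate $G$, and so do the $Y_j$. The action on the tuple is then free. Moreover, the table determines the orbit: the map $w\mapsto(\langle X_i,w\rangle)_i$ identifies $G$ with the group generated by the columns of the table, $Y_j$ with column $j$, and $X_i$ with the $i$th coordinate character. Therefore
$$\mathbf H(\Theta_n(m))=\mathbf H(\mathcal F_m)-\kappa_n+O(m)=2mL_n-u_n(m)+O(m). \tag{9}$$
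The same argument, together with transposition symmetry, gives
$$\mathbf H(\Theta^+)=\mathbf H(\mathcal F_m,E,E')-\kappa_n+O(m)\le2(m+1)L_n-u_n(m)-2f(m)+O(m). \tag{10}$$

Now suppose that $n-1$ and $n$ are regular. Let $u',v'$ denote $u,v$ with their last coordinates deleted. By (3),
$$u'A_{n-1}^{-1}v'=uA^{-1}v-\frac{(uA^{-1}\mathbf e^{\mathsf T})(\mathbf eA^{-1}v)}{\mathbf eA^{-1}\mathbf e^{\mathsf T}}.$$
The entries of $\Theta_{n-1}(m+1)$ arise from $u\in\{\mathbf eA,x_1,\dots,x_m\}$ and $v\in\{A\mathbf e^{\mathsf T},y_1,\dots,y_m\}$. For $u=\mathbf eA$ we have $uA^{-1}v\in\mathbb Z$ and $uA^{-1}\mathbf e^{\mathsf T}=1$, and similarly for $v=A\mathbf e^{\mathsf T}$. So $\Theta_{n-1}(m+1)$ is determined by $\Theta^+$ and the integer parts of the $2m+1$ numbers
$$x_iA^{-1}\mathbf e^{\mathsf T},\qquad\mathbf eA^{-1}y_j,\qquad\mathbf eA^{-1}\mathbf e^{\mathsf T}.$$
These numbers are at most $N^{O(1)}$ in absolute value. Hence $\mathbf H(\Theta_{n-1}(m+1))\le\mathbf H(\Theta^+)+O(m\ell)$. Now use (9) in dimension $n-1$, together with (10) and (4). ∎

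### Differences of random rows

**Lemma 8.** Put $\epsilon=N^{-1/3}$. For all $m\ge0$,
$$\mathbf D(X_{m+1}-X_{m+2}\mid\mathcal F_m)\ge4(1-\epsilon)d(m)-2d(m+1)-2f(m+2)+f(m)-O(\ell^2).$$

*Proof.* All entropies in this proof are conditional on $\mathcal F_m$. Write
$$X=X_{m+1}=W+tE,\qquad X'=X_{m+2}=W'+t'E,$$
where $t,t'$ are the last coordinates of $x_{m+1},x_{m+2}$. Let $a$ and $b$ be copies of $\xi$ conditioned to be even and odd respectively, independent of everything else. We first show that
$$\mathbf H(W+aE)\le L_n-(1-\epsilon)d(m)+O(1). \tag{11}$$

Put $\psi(\mathcal F_m,w)=\log\max(1,|G|\,\mathbb P(X=w\mid\mathcal F_m))$. Then $0\le\psi\le N^2$, the average of $e^\psi$ over $w\in G$ is at most $2$, and $\mathbb E\psi(\mathcal F_m,X)\ge d(m)$. Let $J$ be the number of even coordinates of $x_{m+1}$, so that $\mathbb EJ\ge\alpha n$. Permuting the first $n$ columns and then using Hoeffding's inequality gives
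$$\mathbb E[\psi(\mathcal F_m,X)\mid t\text{ even}]=\frac{\mathbb E[\psi(\mathcal F_m,X)J]}{\mathbb EJ}\ge(1-\epsilon)d(m)-O(1).$$
Conditional on $t$ being even, $(\mathcal F_m,X)$ has the law of $(\mathcal F_m,W+aE)$. So (6) proves (11). The same bound holds with $b$ in place of $a$, and with $W'$ in place of $W$.

Given $a$ and $b$, each of the pairs
$$(W+aE,\ W'+aE),\qquad(W+bE,\ W'+bE)$$
determines $W-W'$. Together they determine $(b-a)E$, where $0<|b-a|\le2B$. Once $E$ is also known, they determine $W$ and $W'$. By (5), (7) and (11),
$$\mathbf H(W-W')+\mathbf H(W,W',E)\le4L_n-4(1-\epsilon)d(m)+O(\ell^2).$$
Since $\mathbf H(t,t')=O(\ell)$,
$$\mathbf H(W,W',E)\ge\mathbf H(X,X',E)-O(\ell)\ge3L_n-2d(m+1)-f(m+2)-O(\ell).$$
Finally, $(X,X')$ and $(W-W',E,t-t')$ each determine $X-X'$, and together they determine $(X,X',E)$. By (7),
$$\mathbf H(X-X')-\mathbf H(W-W')\le\mathbf H(E)-\mathbf H(E\mid X,X')+O(\ell)\le f(m+2)-f(m)+O(\ell).$$
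The last three displays give the lemma. ∎

### Taking differences reduces the deficiency

**Lemma 9.** There is an integer $K=O(\ell^2)$, independent of $n$ and $m$, such that the quantity
$$\delta=d(m+K)-\mathbf D(X_{m+1}-X_{m+2}\mid\mathcal F_m)$$
satisfies $d(m+K)\le15K\delta+O(K\ell)$.

*Proof.* Put $R=2NB$. Choose positive integers $I,k=O(\ell)$ with $2^I\ge10BR$ and $e^{-\alpha k/2}\le1/(NR)$. Set $K=2Ik+4$ and
$$V_j=X_{m+2j-1}-X_{m+2j}\quad(1\le j\le K/2),\qquad Z=\sum_{i=0}^{I-1}2^i\sum_{j=1}^kV_{ik+j}.$$

*Step 1: $Z$ has nearly maximal entropy.* We have $Z=\bar z$ for a row $z$ with independent coordinates, each with characteristic function $\Phi(\theta)=\prod_{i=0}^{I-1}|\phi(2^i\theta)|^{2k}$.

Suppose that $\|\theta\|\ge1/(2R)$, and let $\mathcal B=\{t\in\mathbb Z:|t|\le2B,\ \|t\theta\|<2^{-I}\}$. If $\mathcal B$ had gcd $1$, then $1$ would be a sum of at most $5B$ of its elements. Indeed, for a positive $t_0\in\mathcal B$, we can reach $1\bmod t_0$ with at most $t_0$ elements, and then correct with at most $2B+1$ copies of $\pm t_0$. This would give $\|\theta\|<5B2^{-I}\le1/(2R)$, a contradiction.

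So $\mathcal B\subset p\mathbb Z$ for some prime $p$. With probability at least $\alpha$ we therefore have $\|\eta\theta\|\ge2^{-I}$, and then $\|2^i\eta\theta\|\ge1/4$ for some $0\le i<I$. By (2),
$$\Phi(\theta)\le e^{-\alpha k/2}\le1/(NR).$$

Let $A$ be invertible. The characters of $\mathbb Z^n/\mathbb Z^nA$ are the $\theta\in(\mathbb R/\mathbb Z)^n$ with $A\theta=0$. Partition $\mathbb R/\mathbb Z$ into $R$ equal arcs, one centred at $0$. Each of the resulting $R^n$ cells contains at most one character. This is because a real vector $\theta$ with $|\theta|_\infty\le1/R$ and $A\theta\in\mathbb Z^n$ has $A\theta=0$. Thus, given $A$ and the labelling, every value of $Z$ has probability at most
$$\frac1{|G|}\sum_\theta\prod_{l=1}^n\Phi(\theta_l)\le\frac{(1+1/N)^n}{|G|}\le\frac3{|G|}.$$
The row $z$ is independent of $A$, the labelling, $\mathcal F_m$ and $V_{K/2}$ jointly. So
$$\mathbf H(Z+V_{K/2}\mid\mathcal F_m)\ge L_n-\log3. \tag{12}$$

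*Step 2: short sums.* From now on all entropies are conditional on $\mathcal F_m$. Put $h=L_n-d(m+K)$. Each of $X_{m+1},\dots,X_{m+K}$ has entropy at least $h$ given the others. So each $V_j$ has entropy at least $h$ given the other $V_i$. Also $\mathbf H(V_j)=h+\delta$, whence $\delta\ge0$. The conditional joint law of the $V_j$ is invariant under permutations and sign changes.

Each of the pairs $(V_1,V_2)$ and $(X_{m+1}-X_{m+4},\,X_{m+3}-X_{m+2})$ determines $V_1+V_2$. Together they determine $(X_{m+i}-X_{m+1})_{i=2,3,4}$, which has entropy at least $3h$. So (7) gives
$$\mathbf H(V_1+V_2)\le h+4\delta.$$
Applying (7) to $(V_1+V_3,V_2)$ and $(V_2+V_3,V_1)$ now gives
$$\mathbf H(V_1+V_2+V_3)\le h+10\delta.$$
For any random $P,Q,S\in G$, applying (7) to $(P,Q)$ and $(P+S,Q-S)$ gives
$$\mathbf H(P+Q)\le\mathbf H(P+S)+\mathbf H(Q-S)-\mathbf H(S\mid P,Q). \tag{13}$$
With $(P,Q,S)=(V_1+V_2,V_2,V_3)$, we obtain
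$$\mathbf H(V_1+2V_2)\le h+14\delta.$$

*Step 3: building $Z$.* Let $P$ be an integer combination of some of the $V_j$. Let $V,V',V''$ denote distinct $V_j$ that do not occur in $P$. Put $\omega(P)=\mathbf H(P+V)-h$, which does not depend on the choice of $V$. By (13) and (5),
$$\omega(P+V')\le\omega(P)+\mathbf H(V'+V''-V)-h\le\omega(P)+10\delta,$$
$$\omega(2P)\le\mathbf H(2P+2V)+\mathbf H(V'-2V)-2h+O(\ell)\le\omega(P)+14\delta+O(\ell).$$
Horner's rule builds $Z$ from $0$ with fewer than $K$ of these operations, and $\omega(0)=\delta$. Hence $\omega(Z)\le15K\delta+O(K\ell)$. On the other hand, (12) says that $\omega(Z)\ge d(m+K)-\log3$. ∎

## 4. Proof of Theorem 2

### Averaging over $m$

Lemmas 8 and 9 give
$$\frac{d(m)}{15K}\le3d(m+K)-4(1-\epsilon)d(m)+2f(m+2)-f(m)+O(\ell^2). \tag{14}$$
Let $M=C_1K^2=O(\ell^4)$, where $C_1$ is a large absolute constant, and let $r=1-1/M$. Define
$$\operatorname{Av}F=(1-r)\sum_{m\ge m_0}r^{m-m_0}F(m),\qquad\Delta_n=\operatorname{Av}d,\qquad U_n=\operatorname{Av}u_n(\cdot+1).$$
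If $F\ge0$, then $\operatorname{Av}F(\cdot+j)\le r^{-j}\operatorname{Av}F$. So averaging (14) gives
$$\Big(\frac1{15K}+4-4\epsilon-3r^{-K}\Big)\Delta_n\le(2r^{-2}-1)\operatorname{Av}f+O(\ell^2).$$
Since $r^{-K}=1+O(1/(C_1K))$ and $\epsilon=o(1/K)$, it follows that
$$\operatorname{Av}f\ge\Big(1+\frac1{20K}\Big)\Delta_n-O(\ell^2).$$
By Lemma 7 and (8),
$$2\operatorname{Av}f\le U_{n-1}-U_n+2r^{-1}\Delta_n+O(\ell^5).$$
Combining the last two displays gives the central inequality
$$\frac{\Delta_n}{20K}\le U_{n-1}-U_n+O(\ell^5). \tag{15}$$

### From the cokernel to the determinant

Put $g_n=\mathbb E\log(|G_n|/s_1)$. This measures how far $G_n$ is from being cyclic.

**Lemma 10.** The following bounds hold.

(a) $\mathbf H(\det A_{n+1})\ge L_n-g_n-O(\ell\Delta_n+\ell^2)$.

(b) $g_{n+1}\le(1-1/m_0)g_n+O(\ell\Delta_n+\ell^2)$.

(c) $-O(\ell)\le U_n\le O(\ell g_n+g_{n-1}+\ell^5\Delta_n+\ell\Delta_{n-1}+\ell^2)$.

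*Proof.* Note that $d(0)\le d(1)\le\Delta_n$. Since $s_i$ has at most $N^2$ prime factors,
$$\frac1{|G|}\sum_{w\in G}\gcd(w^{(i)},s_i)^{1/\ell}\le\sum_{q\mid s_i}q^{1/\ell-1}\le\prod_{j=2}^{N^2+1}(1-j^{1/\ell-1})^{-1}=e^{O(\ell)}.$$
By (6), for $W=X_1$ or $W=Y_1$,
$$\mathbb E\log\gcd(W^{(i)},s_i)\le\ell\Delta_n+O(\ell^2). \tag{16}$$

(a) If $A$ is invertible, then $\langle X_1,Y_1\rangle\equiv-\det A_{n+1}/\det A\pmod1$. So this pairing is determined by $\det A_{n+1}$, $G$ and the sign of $\det A$. The homomorphism $\langle\cdot,Y_1\rangle$ has a kernel of size $|G|/\operatorname{ord}Y_1$. Therefore
$$\mathbf H(\det A_{n+1})+\log3\ge\mathbf H(\langle X_1,Y_1\rangle\mid G,Y_1)\ge\mathbb E\log\operatorname{ord}Y_1-d(1).$$
Now use $\operatorname{ord}Y_1\ge s_1/\gcd(Y_1^{(1)},s_1)$ and (16).

(b) Suppose that $n$ and $n+1$ are regular. Let $\gamma$ be the order of $G_{n+1}$ divided by its exponent. Then $\gamma$ divides $\det A_{n+1}$ and every entry of the adjugate of $A_{n+1}$.

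Choose integer vectors $u,v$ such that $\bar u$ is the second standard generator of $G$ and $\bar v$ is the first. Then $uA^{-1}v\in\mathbb Z$. Multiplying (3) by $\det A_{n+1}$ shows that, for all $a,b\in\mathbb Z$,
$$\gamma\ \Big|\ \frac{|G|}{s_1s_2}\cdot s_2(a-uA^{-1}y_1)\cdot s_1(b-x_1A^{-1}v).$$
The last two factors run through the residue classes $-Y_1^{(2)}\bmod s_2$ and $-X_1^{(1)}\bmod s_1$. Hence
$$\gamma\le\frac{|G|}{s_1s_2}\gcd(Y_1^{(2)},s_2)\gcd(X_1^{(1)},s_1).$$
Regularity gives $|G|/s_1\le s_2^{m_0}$. Take logarithms and expectations, and use (16) and Lemma 6.

(c) Hall's identity (see [CL]) states that the sum of $1/|\operatorname{Aut}G|$ over all finite abelian $p$-groups is $\prod_{j\ge1}(1-p^{-j})^{-1}$. By (8), Gibbs' inequality and Mertens' theorem,
$$U_n\ge u_n(0)=\kappa_n-\mathbf H(G)\ge-\log\sum_{|G|\le2^{N^2}}\frac1{|\operatorname{Aut}G|}\ge-O(\ell).$$

For the upper bound, (8) gives $u_n(m+1)\le u_n(0)+2(m+1)d(m+1)$. In the average of the last term, the indices $m>10M\ell$ contribute $O(1)$, because $d\le N^2$. Thus
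$$U_n\le u_n(0)+O(\ell^5\Delta_n+1).$$
When $n$ is regular,
$$|\operatorname{Aut}G|\le|\operatorname{End}G|=\prod_is_i^{2i-1}\le|G|\,(|G|/s_1)^{2m_0}.$$
So $\kappa_n\le L_n+2m_0g_n+O(1)$. Finally, $\mathbf H(G_n)\ge\mathbf H(\det A_n)-\log3$. Part (a) in dimension $n-1$ and (4) complete the proof. ∎

### The contraction

Put
$$R_n=\ell^{-2}\Delta_n+\ell^{-4}g_n,\qquad\Psi_n=U_n+c\,\ell^{-3}g_{n+1},$$
where $c>0$ is a small constant. By (15) and Lemma 10(b), there is a constant $C$ with
$$R_n\le C(\Psi_{n-1}-\Psi_n)+O(\ell^5). \tag{17}$$
By Lemma 10(b) and (c),
$$-O(\ell)\le\Psi_n\le O\big(\ell^7(R_n+R_{n-1}+1)\big). \tag{18}$$
In particular $\Psi_n\le N^3$. Inserting (17) for $n$ and $n-1$ into (18) gives
$$\Psi_n\le\Lambda(\Psi_{n-2}-\Psi_n)+\Omega,$$
with positive $\Lambda=O(\ell^7)$ and $\Omega=O(\ell^{12})$ independent of $n$. Equivalently,
$$\Psi_n-\Omega\le\frac\Lambda{1+\Lambda}(\Psi_{n-2}-\Omega).$$
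Iterating $\lfloor N/4\rfloor$ times gives $\Psi_{N-2}=O(\ell^{12})$. Then (17) and (18) give $R_{N-1}=O(\ell^{12})$. That is, $\Delta_{N-1}=O(\ell^{14})$ and $g_{N-1}=O(\ell^{16})$. By Lemma 10(a) and (4),
$$\mathbf H(\det A_N)\ge L_N-O(\ell^{16}). \tag{19}$$

### The size of the determinant

Let $c_1,\dots,c_N$ be the columns of $A_N$. Write $|\det A_N|=\prod_{k=0}^{N-1}\rho_k$, where $\rho_k$ is the distance from $c_{N-k}$ to the span of the earlier columns.

For $k\ge1$, choose an orthogonal projection $\Pi_k$ of rank $k$ that depends only on those earlier columns and kills both them and $(1,\dots,1)^{\mathsf T}$. Put $Q_k=|\Pi_kc_{N-k}|^2/(k\sigma^2)$. Centring the column does not change $Q_k$. So $\mathbb EQ_k=1$, and $\operatorname{Var}Q_k=O(1/k)$ by (1).

If $N$ is regular, then $\rho_k\ge N^{-12}$ for all $k$. For $k\ge1$ this gives $\rho_k^2\ge k\sigma^2\max(Q_k,N^{-25-2T})$. Moreover,
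$$\log\max(Q,N^{-25-2T})\ge Q-1-O(\ell)(Q-1)^2\qquad(Q\ge0).$$
Summing over $k$, taking expectations and using Lemma 6, we get $L_N\ge\log\Sigma-O(\ell^2)$. With (19), this is the lower bound in Theorem 2(a).

Next,
$$\mathbb E(\det A_N)^2=N!\det\mathbb E(c_1c_1^{\mathsf T})=\Sigma^2\big(1+N(\mathbb E\xi)^2/\sigma^2\big)=O(N\Sigma^2).$$
Let $\nu$ be the probability measure on $\mathbb Z$ proportional to $(1+a^2/\Sigma^2)^{-1}$. Its normalising sum is $\asymp\Sigma$. By Jensen's inequality, the relative entropy $\mathcal K$ of the law of $\det A_N$ with respect to $\nu$ satisfies
$$0\le\mathcal K\le\log\Sigma+O(\ell)-\mathbf H(\det A_N).$$
This gives the upper bound in (a), and also $\mathcal K=O(\ell^{16})$.

For $\mathcal S$ as in (b), dyadic summation gives $\nu(\mathcal S)=O(e^{-t})$. By Gibbs' inequality,
$$t\,\mathbb P(\det A_N\in\mathcal S)\le\mathcal K+\log(1+e^t\nu(\mathcal S))=O(\ell^{16}).$$
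This proves Theorem 2. ∎

## 5. Proof of Theorem 1

From now on $d$ denotes a square-free positive integer. By Brent and McKay [BM] (see [OS, Lemma 2.1]), a uniform $k\times k$ matrix over $\mathbb Z/d^2$ has determinant zero with probability
$$b_k(d)=\prod_{p\mid d}\Big(1-\prod_{j=2}^{k+1}(1-p^{-j})\Big)\le\prod_{p\mid d}\frac1{p(p-1)}=O(d^{-3/2}).$$

**Lemma 11.** Let $k=\lceil3N^{1/5}/\alpha\rceil$ and $q=d^2\le\exp(N^{1/5})$. Then
$$\mathbb P(q\mid\det A_N)=b_k(d)+O(\exp(-N^{1/5})).$$

*Proof.* For $\theta\in(q^{-1}\mathbb Z/\mathbb Z)^N$, put $F(\theta)=\sum_l\mathbb E\|\eta\theta_l\|^2$. Call $\theta\ne0$ *bad* if $F(\theta)\le\sqrt N$ and every nonzero multiple of $\theta$ has at least $N^{2/3}$ nonzero coordinates.

Let $c$ be a column of $A_N$. Let $\tilde c$ have independent coordinates, each equal to a copy of $\eta$ with probability $\tau=1/(40\sqrt N)$ and to $0$ otherwise. By (2) and the inequality $1-\cos2\pi x\le2\pi^2\|x\|^2$,
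$$|\mathbb Ee^{2\pi i\theta\cdot c}|\le e^{-F(\theta)},\qquad\mathbb Ee^{2\pi i\theta\cdot\tilde c}\ge e^{-F(\theta)/\sqrt N}.$$
Fix a bad $\theta$, and let $\Gamma$ be the group that it generates. Put
$$S=\sum_{\gamma\in\Gamma\setminus0}e^{-F(\gamma)},\qquad\tilde S=\sum_{\gamma\in\Gamma\setminus0}e^{-F(\gamma)/\sqrt N}\ge e^{-1}.$$
Fourier inversion gives
$$\rho(\theta):=\mathbb P(\theta\cdot c=0)\le\frac{1+S}{|\Gamma|},\qquad\tilde\rho(\theta):=\mathbb P(\theta\cdot\tilde c=0)\ge\frac{1+\tilde S}{|\Gamma|}\ge\frac1q.$$

The sets $\Gamma_s=\{\gamma\in\Gamma:F(\gamma)\le s\}$ satisfy $\Gamma_s+\Gamma_s\subset\Gamma_{4s}$. The average of $F$ over any subgroup of $\Gamma$ of prime order is at least $\alpha N^{2/3}/16$. So for $0\le s\le\sqrt N$, the set $\Gamma_s+\Gamma_s$ contains $0$ but no nontrivial subgroup, and its stabiliser is trivial. Kneser's theorem gives $|\Gamma_{4s}|-1\ge2(|\Gamma_s|-1)$. Hence
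$$S=\int_0^\infty(|\Gamma_s|-1)e^{-s}\,ds\le\tfrac12\tilde S+qe^{-\sqrt N}.$$
Since $\tilde S\ge e^{-1}$, it follows that $\tilde\rho(\theta)\ge1.1\rho(\theta)$.

Let $j=\lceil N^{3/4}\rceil$, and sample $N-j$ independent copies of $\tilde c$. By Odlyzko's bound, each lies in the span of its predecessors modulo some $p\mid q$ with conditional probability at most $q(1-\alpha\tau)^j=o(1/q)$. So with probability at least $(1.05\rho(\theta))^{N-j}$, they are all annihilated by $\theta$ and are independent modulo every $p\mid q$. Any such independent tuple is annihilated by exactly $q^j$ vectors $\theta$. Therefore
$$\sum_{\theta\text{ bad}}\rho(\theta)^{N-j}\le q^j\,1.05^{-(N-j)}\le e^{-N/30}.$$

Together with Lemma 5, this shows that, apart from an event of exponentially small probability, every nonzero $\theta$ annihilating the first $N-k$ columns of $A_N$ has $F(\theta)>\sqrt N$. These columns are also independent modulo every $p\mid q$, except with probability at most $qN(1-\alpha)^k\le\exp(-N^{1/5})$.

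Condition on columns with both properties. The quotient of $(\mathbb Z/q)^N$ by their span is $(\mathbb Z/q)^k$. Up to a unit, $\det A_N\bmod q$ is the determinant of the images of the last $k$ columns in this quotient. These images are independent, and their nontrivial Fourier coefficients are at most $e^{-\sqrt N}$ in absolute value. So their joint law is within $kq^ke^{-\sqrt N}\le e^{-\sqrt N/2}$ of uniform in total variation. ∎

We now sieve. Let $Q$ be the product of the primes $p\le z$ with $p^2\mid\det A_N$. If $Q>1$, fix a prime $p\mid Q$ and pair each divisor $d$ of $Q/p$ with $pd$. This shows that
$$\Big|\mathbf 1_{Q=1}-\sum_{d\mid Q,\ d\le z}\mu(d)\Big|\le\#\{d\mid Q:z<d\le z^2\}.$$
Consequently, if $\mathbb P(d^2\mid\det A_N)=b_k(d)+O(z^{-3})$ for all square-free $d\le z^2$, then
$$\mathbb P(Q=1)=\sum_d\mu(d)b_k(d)+O(z^{-1/2})=\mathfrak S_k+O(z^{-1/2}). \tag{20}$$
By Lemma 11, this applies with $z=\exp(N^{1/5}/4)$. Also $\mathfrak S_k=\prod_{j\ge2}\zeta(j)^{-1}+O(2^{-k})$.

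Finally, let $\mathcal S$ be the set of integers, including $0$, that are divisible by $p^2$ for some prime $p>z$. It has at most $5x/z$ elements in $[-x,x]$ for each $x\ge\Sigma$. By Theorem 2(b),
$$\mathbb P(\det A_N\in\mathcal S)=O(\ell^{16}N^{-1/5})=O(N^{-1/6}).$$
This proves Theorem 1. ∎

## 6. Proof of Corollary 3

For $H\le N^{100}$, the uniform law on $[-H,H]\cap\mathbb Z$ satisfies (1) with $\alpha=1/3$ and $T=100$, so Theorem 1 applies. Assume now that $H>N^{100}$.

**Claim.** Suppose that a lattice $\Lambda\subset\mathbb Z^N$ of index $q$ contains $N$ independent vectors of $[-H,H]^N$. Then it has $O((2H)^Nq^{-3/4})$ points in that cube.

*Proof.* Put $s=H/N^2$. The indicator of the cube is at most twice the convolution of the indicator of its $(1+1/N)$-dilate with $s^{-N}e^{-\pi|x|^2/s^2}$. By Poisson summation, the number of points is
$$O\Big(\frac{(2H)^N}q\sum_{\theta\in\Lambda^*}e^{-\pi s^2|\theta|^2}\Big).$$
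Banaszczyk's bound [Ba, Lemma 1.5] says that the terms with $|\theta|\le\sqrt N/s$ contribute at least half of this sum.

Let these $\theta$ span a space of dimension $k$. The hypothesis on $\Lambda$ makes them $1/(H\sqrt N)$-separated, so there are at most $(1+2N^3)^k\le N^{4k}$ of them. Choose $k$ independent ones. Their combinations with integer coefficients in $[0,H/N^4]$ differ by vectors of length less than $1$, and so are distinct in $\Lambda^*/\mathbb Z^N$. Thus $q\ge N^{96k}$, and the sum is $O(q^{1/4})$. ∎

Take $z=N^{10}$. For $d\le z^2$, the matrix $A_N\bmod d^2$ is within $N^2z^4/H\le z^{-3}$ of uniform in total variation. So (20) holds with $k=N$. Also $\mathbb P(\det A_N=0)\le N/H$. It remains to treat the event that $\det A_N\neq0$ and $p^2\mid\det A_N$ for some $p>z$.

First suppose that some $N-1$ columns are independent modulo $p$. Given them, the remaining column must lie in a lattice of index $p^2$. If this can happen with nonzero determinant, the Claim applies to that lattice. The total probability of this case is $O(N\sum_{p>z}p^{-3/2})=O(N^{-4})$.

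Otherwise at least two of the $N$ steps fail for $p$, in the sense of Lemma 6. Each step fails with conditional probability at most $1/p+1/H$. So the primes $z<p\le H$ contribute $O(N^2/z)$. A nonzero minor has at most $2N$ prime factors greater than $H$. Conditioning on the first failure, as in Lemma 6, shows that the primes $p>H$ contribute $O(N^3/H)$. This proves Corollary 3. ∎
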